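\documentclass[reqno,12pt]{article}
\usepackage[a4paper,textwidth=425pt,textheight=650pt]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Defi}[Thm]{Definition}
\numberwithin{equation}{section}

\def\C{{\mathbb C}}\def\R{{\mathbb R}}\def\Z{{\mathbb Z}}
\def\fa{{\mathfrak a}}\def\fc{{\mathfrak c}}\def\fg{{\mathfrak g}}
\def\fh{{\mathfrak h}}\def\fk{{\mathfrak k}}\def\fp{{\mathfrak p}}
\def\fq{{\mathfrak q}}\def\fu{{\mathfrak u}}
\def\cA{{\mathcal A}}\def\cC{{\mathcal C}}\def\cD{{\mathcal D}}
\def\cG{{\mathcal G}}\def\cI{{\mathcal I}}\def\cN{{\mathcal N}}
\def\cO{{\mathcal O}}\def\cP{{\mathcal P}}\def\cS{{\mathcal S}}
\def\cV{{\mathcal V}}\def\cW{{\mathcal W}}\def\cY{{\mathcal Y}}
\def\bu{{\mathbf u}}
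\def\Re{\operatorname{Re}}\def\Im{\operatorname{Im}}
\def\Ad{\operatorname{Ad}}\def\ad{\operatorname{ad}}
\def\Exp{\operatorname{Exp}}\def\Int{\operatorname{Int}}
\def\grad{\operatorname{grad}}\def\Div{\operatorname{div}}
\def\supp{\operatorname{supp}}\def\SO{\mathrm{SO}}
\def\dotvar{\,\cdot\,}

\title{A limit formula for orbital integrals on semisimple symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\begin{abstract}
We prove that on every semisimple symmetric space the value of a test function at the origin is the limit of a finite sum of derivatives of its regular orbital integrals, taken along rays in the Cartan subspaces. This solves Helgason's problem on orbital integrals for semisimple spaces of arbitrary rank. The formula comes from an explicit identity, which relates the analytically continued expansions of the orbital integrals to mean values on the dual Riemannian form. If the root multiplicities are even, we express the formula in terms of shift operators. We end with a space for which no single Cartan subspace suffices.
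\end{abstract}

%%% ----------------------------------------------------------------------
\section*{Introduction}\addcontentsline{toc}{section}{Introduction}
%%% ----------------------------------------------------------------------
In this article we recover a function on a semisimple symmetric space $G/H$ from its integrals over the regular $H$-orbits near the origin.

If $H$ is compact, then the orbits shrink to the origin and the mean values of a function $f$ tend to $f(eH)$. If $H$ is not compact, then the orbits accumulate on a cone and the orbital integrals are in general unbounded. For a semisimple Lie group, Harish-Chandra showed that $f(e)$ is nevertheless the limit of a derivative of the normalized orbital integral on a fundamental Cartan subgroup \cite{HC57,HC64}. Gelfand and Graev \cite{GG} had treated classical groups before. This limit formula is a basic ingredient in the proof of the Plancherel theorem.

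The problem of expressing a function on a pseudo-Riemannian homogeneous space in terms of its orbital integrals was posed by Helgason, who solved it by a limit formula for the Lorentzian spaces of constant curvature and even dimension; see \cite{He59} and \cite[Chapter I, \S6]{He84}. Orloff \cite{Or} extended the solution to semisimple symmetric spaces of rank $1$, and Grouy \cite{Gr} treated the solvable Lorentzian spaces of Cahen and Wallach. The spaces $G_\C/G_\R$ have the same isotropy representation as a group, and their orbital integrals were inverted by Harinck \cite{Ha}. Harinck and Jacquet \cite{HJ} described the orbital integrals for one further pair of rank $2$. To our knowledge no limit formula was known for general spaces of rank larger than $1$. Harish-Chandra's method rests on the fact that the radial parts of the invariant differential operators are conjugate to operators with constant coefficients, and this fails for general root multiplicities.

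That the orbital integrals determine $f(eH)$ is not in question. By integrating them over the Cartan subspaces one obtains the Riesz potentials of $f$, as in \cite{GG}. The problem is to find a pointwise formula, which uses only finitely many derivatives along finitely many rays.

We give such a formula for every semisimple symmetric space. On a Cartan subspace $\fc=\fc_+\oplus\fc_-$, with split part $\fc_+$ and compact part $\fc_-$, the orbital integral has an asymptotic expansion at the origin in functions that are homogeneous up to logarithms. We continue the term of degree $0$ analytically from $Y_++Y_-$ to $Y_++iY_-$, which is a point of the dual Riemannian form of Flensted-Jensen \cite{FJ}. We show that the sum of these continuations over the Cartan subspaces and the Weyl group, with explicit weights, equals $f(eH)$. Since the terms satisfy a system of differential equations of finite rank, the continuation can be replaced by a differential operator. In general this operator is obtained by solving an explicit linear ordinary differential equation. For even multiplicities we give a formula in closed form. Unlike Harish-Chandra's formula for groups, ours involves all Cartan subspaces, and in general one cannot do with only one of them.

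Section \ref{Section Setup} contains the structure theory and the first properties of the orbital integrals. The main theorem is stated and proved in Section \ref{Section Limit}. In Section \ref{Section Even} we treat even multiplicities, and in Section \ref{Section Example} we show that for $\SO(3,2)_e/\SO(2,2)_e$ both Cartan subspaces are needed.

%%% ----------------------------------------------------------------------
\section{Cartan subspaces, orbital integrals and Dunkl operators}
\label{Section Setup}
%%% ----------------------------------------------------------------------
\subsection{The dual Riemannian form}
Let $G$ be a connected semisimple Lie group with finite center, $\sigma$ an involution of $G$ and $H$ an open subgroup of $G^\sigma$. Let $\theta$ be a Cartan involution commuting with $\sigma$, and let
$$
\fg=\fh\oplus\fq=\fk\oplus\fp
$$
be the eigenspace decompositions for $\sigma$ and $\theta$. We assume that $n:=\dim\fq>0$. We write $hY$ for $\Ad(h)Y$, and $\Exp Y=\exp(Y)H$ for $Y\in\fq$.

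Let $B$ be the Killing form. We put $Q(Y)=B(Y,Y)$ for $Y\in\fq_\C$ and $|Y|^2=-B(Y,\theta Y)$ for $Y\in\fq$. We decompose $Y\in\fq$ as $Y=Y_++Y_-$ with $Y_+\in\fq\cap\fp$ and $Y_-\in\fq\cap\fk$. Then $Q(Y)=|Y_+|^2-|Y_-|^2$. Define
$$
\fq^d=(\fq\cap\fp)\oplus i(\fq\cap\fk),\qquad
\fu=(\fh\cap\fk)\oplus i(\fh\cap\fp),\qquad
Y^d=Y_++iY_-.
$$
The sum $\fu\oplus\fq^d$ is a Cartan decomposition of a real form of $\fg_\C$, and $Y\mapsto Y^d$ is an isometry from $(\fq,|\cdot|^2)$ onto $(\fq^d,Q)$. Lebesgue measures are normalized by these Euclidean structures. Let $U$ be the compact connected subgroup of $\Int(\fg_\C)$ with Lie algebra $\fu$, with Haar measure of mass $1$.

Let $\cI$ be the algebra of $U$-invariant polynomials on $\fq_\C$. By \cite{KR} these polynomials are invariant under all elements of $\Int(\fg_\C)$ that commute with $\sigma$, hence under $H$. We fix algebraically independent homogeneous generators $p_1,\dots,p_r$ of $\cI$ that are real on $\fq$. Here $r$ is the rank of $G/H$. We put
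$$
m=n-r.
$$

\subsection{Cartan subspaces}
We refer to \cite{KR,OM} for the facts in this subsection. A Cartan subspace is a maximal abelian subspace of $\fq$ that consists of semisimple elements. There are finitely many $H$-conjugacy classes of Cartan subspaces, and we fix a set $\cC$ of $\theta$-stable representatives.

Let $\fc=\fc_+\oplus\fc_-\in\cC$, where $\fc_+=\fc\cap\fp$ and $\fc_-=\fc\cap\fk$, and put $r_\pm=\dim\fc_\pm$. The space $\fc^d=\fc_+\oplus i\fc_-$ is maximal abelian in $\fq^d$. Let $\Sigma$ be its root system, with multiplicities $m_\alpha$, a positive system $\Sigma^+$ and Weyl group $W$. Let $\cP$ be the algebra of polynomials on $\fc_\C$. Restriction identifies $\cI$ with $\cP^W$. We define
$$
\Delta=\prod_{\alpha\in\Sigma}\alpha\in\cI,\qquad
J=\prod_{\alpha\in\Sigma^+}|\alpha|^{m_\alpha}.
$$
The function $J$ is homogeneous of degree $\sum_{\alpha\in\Sigma^+}m_\alpha=m$. An element $Y\in\fq_\C$ is called regular if $\Delta(Y)\neq0$. The sets of regular elements in $\fq$, $\fc$ and $\fc_\C$ are denoted by $\fq'$, $\fc'$ and $\fc_\C'$.

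The group $W_H(\fc)=N_H(\fc)/Z_H(\fc)$ is a subgroup of $W$. The set $\fq'$ is the disjoint union of the open sets $H\fc'$ with $\fc\in\cC$, and
\begin{equation}\label{eq covering}
H/Z_H(\fc)\times\fc'\to H\fc';\qquad (h,Y)\mapsto hY
\end{equation}
is a covering with $|W_H(\fc)|$ sheets. Since $\Delta$ is invariant, it follows that $H/Z_H(\fc)\times C\to\fq$ is proper for every compact $C\subset\fc'$.

\subsection{Orbital integrals}
There is a constant $\kappa>0$, independent of $\fc$, such that for regular $Z\in\fc^d$ the orbit $UZ$ has volume $\kappa J(Z)$. For $Y\in\fc'$ the tangent space $[\fh,Y]$ of $HY$ is the orthocomplement of $\fc$ in $\fq$. Hence $B$ induces a pseudo-Riemannian volume $dv$ on $HY$. The pull-back of $dv$ to $H/Z_H(\fc)$ equals $\kappa J(Y)\,dh$ for an invariant measure $dh$ that is independent of $Y$. We use this measure to define, for $\phi\in C_c^\infty(\fq)$ and $f\in C_c^\infty(G/H)$,
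$$
M\phi(Y)=\int_{H/Z_H(\fc)}\phi(hY)\,dh,\qquad
Mf(Y)=\int_{H/Z_H(\fc)}f(h\Exp Y)\,dh.
$$
If $H$ is compact, these are mean values. The covering (\ref{eq covering}) gives Weyl's integration formula
\begin{equation}\label{eq Weyl}
\int_\fq\phi(Y)\,dY=\kappa\sum_{\fc\in\cC}\frac1{|W_H(\fc)|}\int_\fc M\phi(Y)J(Y)\,dY .
\end{equation}
We need $Mf(Y)$ only for small $Y$. The next lemma shows that it converges there, and reduces its study to that of $M\phi$.

\begin{Lemma}\label{Lemma transfer}
For every $f\in C_c^\infty(G/H)$ there is a $\phi\in C_c^\infty(\fq)$ that agrees with $f\circ\Exp$ on an $H$-invariant neighborhood of $0$.
\end{Lemma}

\begin{proof}
Let $\Omega$ be the set of $Y\in\fq$ for which all eigenvalues of $\ad Y$ have modulus at most $\frac12$. The continuous map $gH\mapsto\Ad(g\sigma(g)^{-1})$ sends $\Exp Y$ to $e^{2\ad Y}$. The principal logarithm is continuous on the closed set of endomorphisms with spectrum in $\{e^z:|z|\le1\}$, and for $Y\in\Omega$ it sends $e^{2\ad Y}$ to $2\ad Y$. Hence $\{Y\in\Omega:\Exp Y\in\supp f\}$ is bounded. Now multiply $f\circ\Exp$ by a smooth function of the characteristic polynomial of $\ad Y$ that vanishes outside $\Omega$ and equals $1$ near $Y=0$.
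\end{proof}

We fix $\fc\in\cC$ and write $\cO$ for the space of all functions $M\phi$ on $\fc'$ with $\phi\in C_c^\infty(\fq)$.

\begin{Lemma}\label{Lemma bounded}
Every $F\in\cO$ is smooth and has bounded support, and $JF$ is bounded on $\fc'$.
\end{Lemma}

\begin{proof}
Let $F=M\phi$. Smoothness follows from the properness noted after (\ref{eq covering}). The support is bounded because $(p_1,\dots,p_r)$ is a proper map on $\fc$.

The Gram matrix of $B$ in a Euclidean orthonormal frame has norm at most $1$. Therefore $dv$ is dominated by the Euclidean $m$-dimensional volume on $HY$. The orbit $HY$ is open in a fiber of $(p_1,\dots,p_r)$, and the $dp_i$ are independent along it. By B\'ezout's theorem an affine $r$-plane that meets $HY$ transversally does so in at most $\prod_i\deg p_i$ points. Almost every $r$-plane is transversal. Crofton's formula therefore bounds the Euclidean volume of $HY\cap\supp\phi$ independently of $Y$.
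\end{proof}

Gradients are taken with respect to $B$. Let $\Box_\fq$ and $\Box_\fc$ be the Laplacians of $B$ on $\fq$ and $\fc$, and let $\partial_\alpha$ be the derivative along the vector in $\fc_\C$ dual to $\alpha$. On $\fc'$ we define
$$
L=J^{-1}\Div\circ J\grad=\Box_\fc+\sum_{\alpha\in\Sigma^+}\frac{m_\alpha}{\alpha}\partial_\alpha .
$$
Let $\cA$ be the algebra of differential operators on $\fc'$ generated by $L$ and $\cI$. It is graded by homogeneity, with $L$ of degree $-2$. For $p\in\cI$ we have $[L,p]=2\grad p+L(p)$ and $L(p)\in\cI$. Thus $\cA$ contains the vector fields $\grad p$, and in particular the Euler field $E=\frac12\grad Q$.

\begin{Lemma}\label{Lemma module}
\quad
\begin{enumerate}[(i)]
\item The space $\cO$ is stable under $\cA$.
\item Every differential operator with coefficients in $\cP[\Delta^{-1}]$ belongs to $\cP[\Delta^{-1}]\cA$.
\end{enumerate}
\end{Lemma}

\begin{proof}
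Clearly $M(p\phi)=pM\phi$ for $p\in\cI$. Let $\psi\in C_c^\infty(\fc')$ have small support. It extends to a smooth $H$-invariant function $\tilde\psi$ on $\fq$ with support $H\supp\psi$, and $\grad\tilde\psi(hY)=h\grad\psi(Y)$ for $Y\in\supp\psi$. Hence
\begin{align*}
\kappa\int_\fc M(\Box_\fq\phi)\psi J\,dY
&=-\int_\fq B(\grad\phi,\grad\tilde\psi)\,dY\\
&=-\kappa\int_\fc B(\grad M\phi,\grad\psi)J\,dY .
\end{align*}
This shows that $M(\Box_\fq\phi)=LM\phi$, and (i) follows.

The Jacobian of $p_1,\dots,p_r$ on $\fc_\C$ divides $\Delta$. Hence the fields $\grad p_i$ form a basis of the module of derivations of $\cP[\Delta^{-1}]$. This implies (ii).
\end{proof}

\subsection{Dunkl operators}
Put $k_\alpha=m_\alpha/2$. The Dunkl operators
$$
T_v=\partial_v+\sum_{\alpha\in\Sigma^+}k_\alpha\frac{\alpha(v)}{\alpha}(1-s_\alpha)\qquad(v\in\fc_\C)
$$
preserve $\cP$ and commute with each other \cite{Du89}. Thus $B(v,\dotvar)\mapsto T_v$ extends to a $W$-equivariant homomorphism $p\mapsto p(T)$ on $\cP$. The commutator of $T_v$ with a linear form lies in the group algebra $\C W$. By \cite{Hec}, for homogeneous $p$ of degree $l$
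\begin{equation}\label{eq Heckman}
p(T)=\frac1{2^l\,l!}\big(\ad Q(T)\big)^l(p).
\end{equation}
For $p\in\cP$ let $D_p$ be the differential operator with coefficients in $\cP[\Delta^{-1}]$ that agrees with $p(T)$ on $\cI$. It is unique, since the $p_i$ are local coordinates on $\fc_\C'$. If $p$ is homogeneous of degree $l$, then $D_p$ has order at most $l$ and is homogeneous of degree $-l$. We have $D_Q=L$, so that $D_p\in\cA$ for $p\in\cI$ by (\ref{eq Heckman}). By evaluating both sides on $\cI$ one finds for $p\in\cP$
\begin{align}
\label{eq product}D_{pq}&=D_pD_q\qquad(q\in\cI),\\
\label{eq derivative}\partial_v\circ D_p&=D_{B(v,\dotvar)p}-\sum_{\alpha\in\Sigma^+}k_\alpha\frac{\alpha(v)}\alpha D_{p-s_\alpha p}\qquad(v\in\fc_\C).
\end{align}

The following lemma is a version of the local finiteness of the Euler element on category $\cO$ for rational Cherednik algebras \cite{GGOR}.

\begin{Lemma}\label{Lemma b-function}
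For every $N\geq1$ there is a monic polynomial $b$ such that $b(E)$ is a finite sum of operators $gA$, with $A\in\cA$ and with $g\in\cI$ homogeneous of degree at least $N$.
\end{Lemma}

\begin{proof}
Let $\cN$ be the span of the operators $gD_p$ with $g,p\in\cP$. By the commutation relations, $p(T)\circ g$ is a sum of operators $g'p'(T)w$ with $g',p'\in\cP$ and $w\in W$. Therefore $\cN\cI\subset\cN$. Also $\cN L\subset\cN$ by (\ref{eq product}), and hence $\cA\subset\cN$.

Let $\cI\otimes\cI$ act on $\cN$ by $(g\otimes q)\cdot D=gDD_q$. By (\ref{eq product}) the module $\cN$ is a quotient of $\cP\otimes\cP$, so it is finitely generated. As $\cI\otimes\cI$ is Noetherian, the submodule $\cA$ has finitely many homogeneous generators $A_j$. Every power of $E$ is thus a sum of terms $gA_jD_q$ with $g,q\in\cI$ homogeneous and $\deg q=\deg g+\deg A_j$. The terms with $\deg g<N$ span a space of finite dimension. Modulo the other terms the powers of $E$ are therefore linearly dependent.
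\end{proof}

\subsection{Wick rotation}
For $Y\in\fc$ we define the arc
$$
Y(\psi)=Y_++e^{i\psi}Y_-\qquad(0\le\psi\le\tfrac\pi2)
$$
from $Y$ to $Y^d$. A root $\alpha$ is real on $\fc_+$ and imaginary on $\fc_-$. If $\alpha(Y)=a+ib$ with $a,b\in\R$, then $\alpha(Y^d)=a-b$ and
\begin{equation}\label{eq root on arc}
|\alpha(Y(\psi))|^2=(1-\sin\psi)\,|\alpha(Y)|^2+\sin\psi\,|\alpha(Y^d)|^2.
\end{equation}
Let $\fc''=\{Y\in\fc:\Delta(Y^d)\ne0\}$. Then $\fc''\subset\fc'$, and for $Y\in\fc''$ the whole arc lies in $\fc'_\C$.

\begin{Defi}
Let $u$ be a real analytic function on $\fc'$ whose germs can be continued along all paths in $\fc_\C'$. For $Y\in\fc''$ we denote by $\cW u(Y)$ the value at $Y^d$ of the continuation of $u$ along the arc $Y(\psi)$.
\end{Defi}

For $Y\in\fc''$ we define
$$
\mu(Y)=\sum_{\substack{\alpha\in\Sigma^+\\ |\Im\alpha(Y)|>|\Re\alpha(Y)|}}m_\alpha,\qquad
\nu(\fc)=\dim(\fq\cap\fk)-\dim\fc_-,
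$$
and the weight
$$
\omega(Y)=\frac{i^{\,\mu(Y)-\nu(\fc)}}{|W_H(\fc)|}.
$$
Note that $\theta\alpha$ is a root with the same multiplicity as $\alpha$, and that $\theta\alpha(Y)=-a+ib$. The equality $|a|=|b|$ forces $\alpha$ or $\theta\alpha$ to vanish at $Y^d$. Hence $\omega$ is locally constant on $\fc''$.

\begin{Lemma}\label{Lemma phase}
$\cW J(Y)=i^{\mu(Y)}J(Y^d)$ for $Y\in\fc''$.
\end{Lemma}

\begin{proof}
The square of $\prod_{\alpha\in\Sigma^+}\alpha^{m_\alpha}$ is real on $\fc$, so locally on $\fc'$ the function $J$ is a constant multiple of this polynomial. Therefore
$$
\cW J(Y)=J(Y)\prod_{\alpha\in\Sigma^+}\Big(\frac{\alpha(Y^d)}{\alpha(Y)}\Big)^{m_\alpha},
$$
which has modulus $J(Y^d)$. The ratio $(a-b)/(a+ib)$ depends only on $\pm\alpha$. It equals $1$ if $\theta\alpha=-\alpha$, and $i$ if $\theta\alpha=\alpha$. Otherwise the product of the ratios for $\alpha$ and $\theta\alpha$ is $(a^2-b^2)/(a^2+b^2)$, which is negative exactly when $|b|>|a|$.
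\end{proof}

Finally, for a regular element $Z\in\fq^d$ we put
$$
\cY(Z)=\bigcup_{\fc\in\cC}\{Y\in\fc:Y^d\in UZ\}.
$$
This finite set has $|W|$ elements in each $\fc''$.

%%% ----------------------------------------------------------------------
\section{The limit formula}
\label{Section Limit}
%%% ----------------------------------------------------------------------
\subsection{Main theorem}
We call a smooth function $u$ on $\fc'$ quasi-homogeneous of degree $\lambda$ if $(E-\lambda)^ju=0$ for some $j$. For such a function and $z\in\C$ we put
$$
e^{zE}u=e^{z\lambda}\sum_{j\geq 0}\frac{z^j}{j!}(E-\lambda)^ju.
$$
Then $u(e^zY)=(e^{zE}u)(Y)$ for real $z$. If $u$ is continued analytically, this remains true for complex $z$.

For $f\in C_c^\infty(G/H)$ let $f_\lambda$ be the term of degree $\lambda$ in the Taylor series of $f\circ\Exp$ at $0$, viewed as a polynomial on $\fq_\C$. We set $f_\lambda=0$ if $\lambda$ is not a non-negative integer.

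\begin{Thm}\label{Thm main}
Let $G/H$ be a semisimple symmetric space and let $f\in C_c^\infty(G/H)$.
\begin{enumerate}[(i)]
\item For every $\fc\in\cC$ there is an asymptotic expansion
$$
Mf(tY)\sim\sum_{\lambda\in\frac12\Z,\ \lambda\ge-m}M_\lambda f(tY)\qquad(Y\in\fc',\ t\downarrow0),
$$
where $M_\lambda f$ is real analytic on $\fc'$ and quasi-homogeneous of degree $\lambda$. The germs of $M_\lambda f$ can be continued along all paths in $\fc_\C'$.
\item For every regular $Z\in\fq^d$ and every $\lambda$
\begin{equation}\label{eq main}
\sum_{Y\in\cY(Z)}\omega(Y)\,\cW(M_\lambda f)(Y)=\int_Uf_\lambda(uZ)\,du .
\end{equation}
In particular
$$
f(eH)=\sum_{Y\in\cY(Z)}\omega(Y)\,\cW(M_0f)(Y).
$$
\item For every $\fc\in\cC$ and $Y\in\fc''$ there is a differential operator $\cD_Y$ on $\fc$, with constant coefficients, of order at most $2m$ and independent of $f$, such that for every regular $Z\in\fq^d$
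\begin{equation}\label{eq limit}
f(eH)=\lim_{t\downarrow0}\sum_{Y\in\cY(Z)}\omega(Y)\,\cD_Y\big[Mf(t\dotvar)\big](Y).
\end{equation}
\end{enumerate}
\end{Thm}

The operators $\cD_Y$ are constructed in Section \ref{Subsection proof iii} from the root system, the multiplicities and the pair $(Y_+,Y_-)$. The value $f(gH)$ is obtained by applying the theorem to $f(g\dotvar)$.

The rest of this section is devoted to the proof. In Sections \ref{Subsection system}--\ref{Subsection oscillatory} we fix $\fc\in\cC$.

\subsection{A system of differential equations}\label{Subsection system}
For $l\ge0$ let $\cS_l$ be the space of smooth functions $u$ on $\fc'$ with $D_qu=0$ for all homogeneous $q\in\cI$ of degree larger than $l$. It is stable under $E$ and under positive dilations. Let $\cV_l$ be the quotient of $\cP$ by the ideal generated by these $q$. This is a graded $W$-module of finite dimension. By (\ref{eq product}) every $u\in\cS_l$ defines a function
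$$
\bu:\fc'\to\cV_l^*;\qquad \bu(Y)(p)=D_pu(Y).
$$
By (\ref{eq derivative}) it satisfies
\begin{equation}\label{eq system}
\partial_v\bu(Y)=\bu(Y)\circ\Gamma(Y,v),
\end{equation}
where $\Gamma(Y,v)$ is the endomorphism of $\cV_l$ given by
$$
\Gamma(Y,v)=B(v,\dotvar)-\sum_{\alpha\in\Sigma^+}k_\alpha\frac{\alpha(v)}{\alpha(Y)}(1-s_\alpha).
$$
This passage to a first order system follows Opdam's treatment of the Bessel equations \cite{Op93}. We further define the endomorphism
$$
E_Y=\deg+\,\Gamma(Y,Y)
$$
of $\cV_l$, where $\deg$ multiplies a homogeneous element by its degree.

\begin{Lemma}\label{Lemma system}
Let $u\in\cS_l$.
\begin{enumerate}[(i)]
\item The function $u$ is real analytic, and its germs can be continued along all paths in $\fc_\C'$.
\item If $u$ is quasi-homogeneous of degree $\lambda\in\C$, then $\bu(Y)\circ(E_Y-\lambda)^j=0$ for some $j$. If moreover $u\neq0$, then $\lambda\in\frac12\Z$.
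\item For all sufficiently large $N$ there is a $C>0$ such that the continuation of $u$ along the arc satisfies
$$
|(\Delta^Nu)(Y(\psi))|\le C\,|\Delta(Y)|^N\|\bu(Y)\|\qquad(Y\in\fc',\ |Y|=1,\ 0\le\psi<\tfrac\pi2).
$$
\end{enumerate}
\end{Lemma}

\begin{proof}
Consider a ball in $\fc_\C'$ and a germ of a solution of (\ref{eq system}) at its center. Integration of (\ref{eq system}) along the radii gives a holomorphic function on the ball that extends the germ. By the identity theorem it solves (\ref{eq system}). This applies to holomorphic germs and to smooth germs on the real form $\fc$, and it proves (i).

For homogeneous $p$ we have $D_pE=(E+\deg p)D_p$. Hence $D_p(Eu)(Y)=\bu(Y)(E_Yp)$, which gives the first assertion in (ii). If $u(Y)\ne0$, it follows that $\lambda$ is an eigenvalue of $E_Y$. Now $E_Y$ is triangular for the grading, with diagonal part $\deg-\frac12z$, where $z=\sum_{\alpha\in\Sigma^+}m_\alpha(1-s_\alpha)$. The element $z$ is central in $\Z W$, so it acts on each irreducible representation by an algebraic integer. This scalar is rational because reflections have integral traces. Thus $\lambda\in\frac12\Z$.

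For (iii) we note that $|\alpha(Y^d)|\le\sqrt2\,|\alpha(Y)|$. By (\ref{eq root on arc}) we then have $|\alpha(Y(\psi))|\le\sqrt2\,|\alpha(Y)|$, and $|\alpha(Y(\psi))|$ is comparable, with absolute constants, to
$$
(\tfrac\pi2-\psi)|\alpha(Y)|+|\alpha(Y^d)|.
$$
Therefore
$$
\int_0^\psi\frac{|\alpha(Y)|}{|\alpha(Y(s))|}\,ds\le C\log\frac{2|\alpha(Y)|}{|\alpha(Y(\psi))|}.
$$
For $|Y|=1$ we also have
$$
\|\Gamma(Y(s),Y'(s))\|\le C\Big(1+\sum_{\alpha\in\Sigma}\frac{|\alpha(Y)|}{|\alpha(Y(s))|}\Big).
$$
Gr\"onwall's inequality now gives $\|\bu(Y(\psi))\|\le C\,|\Delta(Y)/\Delta(Y(\psi))|^N\|\bu(Y)\|$ for some $N$. As the quotient is bounded from below, the same holds for every larger $N$.
\end{proof}

\subsection{Proof of Theorem \ref{Thm main}(i)}
By Lemmas \ref{Lemma transfer} and \ref{Lemma system}(i), the assertion is contained in the following proposition. Its estimates are uniform up to the singular set, which will be needed later.

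\begin{Prop}\label{Prop expansion}
For $F\in\cO$ there are unique quasi-homogeneous functions $F_\lambda$ of degree $\lambda\in\frac12\Z$, equal to zero for $\lambda<-m$, with the following properties.
\begin{enumerate}[(i)]
\item On every bounded subset of $\fc'$ the function $JF_\lambda$ is bounded, and the remainder $R_\lambda F=F-\sum_{\lambda'\le\lambda}F_{\lambda'}$ satisfies
$$
J(Y)\,|R_\lambda F(Y)|\le C|Y|^{\lambda+m+\frac14}.
$$
\item If $A\in\cA$ is homogeneous of degree $l$, then $AF_\lambda=(AF)_{\lambda+l}$. Consequently $AR_\lambda F=R_{\lambda+l}(AF)$.
\item $F_\lambda\in\cS_{\lambda+m}$ for $\lambda\geq-m$.
\end{enumerate}
\end{Prop}

\begin{proof}
Let $N\geq1$ and let $b$ be as in Lemma \ref{Lemma b-function}. We may assume that $\deg b\geq 1$. Let $Y$ range over a bounded subset of $\fc'$, and put
$$
v(t)=\big(J(Y)(E^jF)(tY)\big)_{0\le j<\deg b}\qquad(0<t\le1).
$$
Then $tv'(t)=Sv(t)+h(t)$, where $S$ is the companion matrix of $b$ and the only non-zero entry of $h(t)$ is $J(Y)(b(E)F)(tY)$. By Lemmas \ref{Lemma bounded} and \ref{Lemma module}(i) we have, uniformly in $Y$,
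$$
\|v(1)\|\le C,\qquad\|h(t)\|\le Ct^{N-m}.
$$
Let $\beta<N-m$ be different from the real parts of the eigenvalues of $S$. Let $\Pi$ be the spectral projection for the eigenvalues with real part less than $\beta$, and define
$$
v_0=\Pi v(1)-\int_0^1s^{-S}\Pi h(s)\frac{ds}s .
$$
This vector is bounded and continuous in $Y$. By variation of constants, $v(t)-t^Sv_0$ equals
$$
\int_0^t(t/s)^S\Pi h(s)\frac{ds}s+t^S(1-\Pi)v(1)-\int_t^1(t/s)^S(1-\Pi)h(s)\frac{ds}s ,
$$
and each of these terms is $O(t^\beta)$. The first entry gives a finite expansion
\begin{equation}\label{eq expansion}
F(tY)=\sum_{\Re\lambda<\beta}\ \sum_jt^\lambda(\log t)^jc_{\lambda,j}(Y)+O\big(t^\beta/J(Y)\big),
\end{equation}
in which the exponents are, for the moment, complex. The $c_{\lambda,j}$ are continuous, and $Jc_{\lambda,j}$ is bounded on bounded sets. The coefficients of such an expansion are unique, so they do not depend on $N$ and $\beta$. They vanish for $\Re\lambda<-m$, because $t^mF(tY)$ is bounded.

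Put $F_\lambda=c_{\lambda,0}$. Expanding $F(stY)$ in two ways we find
$$
F_\lambda(sY)=\sum_js^\lambda(\log s)^jc_{\lambda,j}(Y)\qquad(s>0).
$$
The expansion (\ref{eq expansion}) is locally uniform on $\fc'$, so it may be differentiated in the sense of distributions. For $A\in\cA$ of degree $l$ we have $A[F(t\dotvar)]=t^{-l}(AF)(t\dotvar)$. Uniqueness of the coefficients gives $AF_\lambda=(AF)_{\lambda+l}$ as distributions. By Lemma \ref{Lemma module}(ii) all derivatives of $F_\lambda$ are then continuous. Hence $F_\lambda$ is smooth and quasi-homogeneous of degree $\lambda$.

If $q\in\cI$ is homogeneous of degree $l>\Re\lambda+m$, then $D_qF_\lambda=(D_qF)_{\lambda-l}=0$. By Lemma \ref{Lemma system}(ii) only exponents in $\frac12\Z$ occur. This proves (ii) and (iii). For (i) we use (\ref{eq expansion}) with $\lambda+\frac14<\beta<\lambda+\frac12$ and with $Y$ on a sphere.
\end{proof}

Let $D$ be a differential operator with smooth coefficients near a point $Y\in\fc'$. Near $Y$ it is a combination, with smooth coefficients, of homogeneous elements of $\cA$. The proposition therefore implies
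\begin{equation}\label{eq differentiated remainder}
D\big[(R_0F)(t\dotvar)\big](Y)=O(t^{\frac14})\qquad(t\downarrow0).
\end{equation}

\subsection{Oscillatory integrals}\label{Subsection oscillatory}
We shall integrate the expansion against $e^{-i\tau Q}$ and let $\tau\to\infty$. The terms are singular along the root hyperplanes, so we integrate by parts along a vector field that is tangent to all of them.

Let $d$ be a common multiple of the degrees of the $p_i$, and put $P=\sum_ip_i^{2d/\deg p_i}$. This invariant is homogeneous of degree $2d$ and positive on $\fc\setminus\{0\}$. The real vector field
$$
\xi=\frac{\grad P}{4dP}
$$
on $\fc\setminus\{0\}$ is homogeneous of degree $-2$ and satisfies $\xi Q=1$. Since $P$ is invariant, each root $\alpha$ divides $\alpha(\grad P)$. Hence the local flow of $\xi$ preserves $\fc'$, and $\xi J/J$ extends to a smooth homogeneous function on $\fc\setminus\{0\}$.

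We say that a smooth function $\Phi$ on $\fc'$ has order $\gamma$ on a set $\Omega\subset\fc$ if for every $K\ge0$
$$
|\xi^K\Phi(Y)|\le C_K|Y|^{\gamma-2K}\qquad(Y\in\Omega\cap\fc').
$$

\begin{Lemma}\label{Lemma parts}
Let $\Phi$ have order $\gamma$ on $\fc$ and let $\eta\in C_c^\infty(\fc\setminus\{0\})$. Then for every $K\geq0$
$$
\Big|\int_\fc\eta(2^{-j}Y)\Phi(Y)e^{-i\tau Q(Y)}\,dY\Big|\le C\,2^{j(\gamma+r)}(1+4^j\tau)^{-K}\qquad(j\in\Z,\ \tau>0),
$$
where $C$ depends on $\Phi$ only through $C_0,\dots,C_K$.
\end{Lemma}

\begin{proof}
Let $g$ be smooth on $\fc'$ and vanish outside a compact subset of $\fc\setminus\{0\}$, and assume that $g$ and $\xi g$ are bounded. The integral of the density $g\,dY$ does not change under the flow of $\xi$. As the flow preserves $\fc'$, we may differentiate under the integral sign, and we obtain $\int(\xi+\Div\xi)g\,dY=0$. Since $\xi Q=1$, the integral in the lemma therefore equals
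$$
(i\tau)^{-K}\int_\fc(\xi+\Div\xi)^K\big(\eta(2^{-j}\dotvar)\Phi\big)\,e^{-i\tau Q}\,dY=O\big(2^{j(\gamma+r)}(4^j\tau)^{-K}\big).
$$
We combine this with the same estimate for $K=0$.
\end{proof}

From now on $\chi\in C_c^\infty(\fc)$ is equal to $1$ near $0$.

\begin{Lemma}\label{Lemma cutoff}
Let $F\in\cO$, let $\lambda\ge-m$ be in $\frac12\Z$ and let $p\in\cI$ be homogeneous. Put $\Phi=pJF_\lambda$ and $\gamma=\lambda+m+\deg p$.
\begin{enumerate}[(i)]
\item $\displaystyle\int_\fc\chi\,pJ\,(R_\lambda F)\,e^{-i\tau Q}\,dY=O\big(\tau^{-\frac{\gamma+r}2-\frac18}\big)$ for $\tau\to\infty$.
\item For $\tau>0$ the limit
$$
I_\Phi(\tau)=\lim_{\epsilon\downarrow0}\int_\fc\Phi(Y)e^{-i\tau Q(Y)-\epsilon|Y|^2}\,dY
$$
exists, and $\int_\fc\chi\Phi e^{-i\tau Q}\,dY=I_\Phi(\tau)+O(\tau^{-K})$ for $\tau\to\infty$ and every $K$.
\end{enumerate}
\end{Lemma}

\begin{proof}
For every smooth function $u$ on $\fc'$ we have
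\begin{equation}\label{eq xi powers}
\xi^K(pJu)=\sum_{j=0}^Kg_j\,J\,(\grad P)^ju,
\end{equation}
where $g_j$ is smooth on $\fc\setminus\{0\}$, independent of $u$ and homogeneous of degree $\deg p-2K-j(2d-2)$. The operator $(\grad P)^j$ lies in $\cA$ and has degree $j(2d-2)$. Proposition \ref{Prop expansion} thus shows that $\chi pJR_\lambda F$ has order $\gamma+\frac14$ on $\fc$. Choose $\eta$ with $\sum_{j\in\Z}\eta(2^{-j}Y)=1$ for $Y\neq 0$. Summing the estimate of Lemma \ref{Lemma parts} over $j$ gives (i).

By (\ref{eq xi powers}) and Proposition \ref{Prop expansion}, each $\xi^K\Phi$ is bounded on $\{Y\in\fc':1\le|Y|\le2\}$. It is also quasi-homogeneous of degree $\gamma-2K$. Hence $\Phi$ has order $\gamma+1$ outside any neighborhood of $0$. The functions $(1-\chi)\Phi e^{-\epsilon|\cdot|^2}$ then have order $\gamma+1$ on $\fc$, uniformly in $\epsilon\ge0$. In their dyadic decomposition $j$ is bounded from below. By Lemma \ref{Lemma parts} the series of integrals converges uniformly in $\epsilon$, and its sum is $O(\tau^{-K})$ for every $K$. This proves (ii).
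\end{proof}

The next proposition evaluates $I_\Phi$ by rotating $\fc_+$ and $\fc_-$ in opposite directions. Powers of $i\tau$ are defined by $\log(i\tau)=\log\tau+\frac{i\pi}2$.

\begin{Prop}\label{Prop rotation}
Let $F\in\cO$ and let $\lambda\geq-m$ be in $\frac12\Z$. There is an $N\ge1$ such that the following holds for every homogeneous $p\in\Delta^N\cI$. The function $\cW\Phi$, where $\Phi=pJF_\lambda$, is bounded by a polynomial on $\fc''$, and
\begin{equation}\label{eq rotation}
I_\Phi(\tau)=i^{r_-}\int_\fc\cW\big[(i\tau)^{-\frac{E+r}2}\Phi\big](Y)\,e^{-|Y|^2}\,dY .
\end{equation}
\end{Prop}

\begin{proof}
Let $u$ be one of the finitely many non-zero functions $(E-\lambda)^jF_\lambda=((E-\lambda)^jF)_\lambda$. By Lemma \ref{Lemma module}(ii) and Proposition \ref{Prop expansion}, the function $|\Delta|^N\|\bu\|$ is bounded on the unit sphere if $N$ is large. We choose $N$ so that this and Lemma \ref{Lemma system}(iii) hold for all these $u$. The degree $\gamma$ of $\Phi$ is positive. Using quasi-homogeneity we obtain for all $j$
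\begin{equation}\label{eq bound on arc}
\big|\big((E-\gamma)^j\Phi\big)(Y(\psi))\big|\le C(1+|Y|)^{\gamma+1}\qquad(Y\in\fc',\ 0\le\psi<\tfrac\pi2).
\end{equation}
Here and below, values at complex points are obtained by analytic continuation. Letting $\psi\uparrow\frac\pi2$ proves the first assertion.

For $\zeta\in\C$ put $\rho_\zeta Y=e^{-\zeta}Y_++e^\zeta Y_-$. If $\alpha(Y)=a+ib\ne0$, then $\alpha(\rho_\zeta Y)=e^{-\zeta}(a+ibe^{2\zeta})$ is non-zero as long as $\Re e^{2\zeta}>0$. For $Y\in\fc'$ the function $\zeta\mapsto\Phi(\rho_\zeta Y)$ therefore extends holomorphically from $\R$ to the strip $|\Im\zeta|<\frac\pi4$. Let $\zeta=x+iy$ with $0\le y<\frac\pi4$. Then $\rho_\zeta Y=e^{-iy}\cdot(\rho_xY)(2y)$, and scalar multiplication preserves $\fc'_\C$. By the monodromy theorem
$$
\Phi(\rho_\zeta Y)=\big(e^{-iyE}\Phi\big)\big((\rho_xY)(2y)\big).
$$
By (\ref{eq bound on arc}) this is $O((1+|Y|)^{\gamma+1})$, uniformly in $y$ and locally uniformly in $x$.

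For $\epsilon,\tau>0$ and $0\le\Im\zeta<\frac\pi4$ we define
$$
\Theta(\zeta)=e^{\zeta(r_--r_+)}\int_\fc\Phi(\rho_\zeta Y)\,
e^{-(\epsilon+i\tau)e^{-2\zeta}|Y_+|^2-(\epsilon-i\tau)e^{2\zeta}|Y_-|^2}\,dY .
$$
The numbers $(\epsilon\pm i\tau)e^{\mp2\zeta}$ have positive real part for $0\le\Im\zeta\le\frac\pi4$. Hence $\Theta$ is continuous, and holomorphic in the interior of the strip. For real $\zeta$ a substitution of variables shows that
$$
\Theta(\zeta)=\Theta(0)=\int_\fc\Phi(Y)e^{-i\tau Q(Y)-\epsilon|Y|^2}\,dY.
$$
It follows that $\Theta$ is constant. We take $\zeta=iy$ and let $y\uparrow\frac\pi4$. As $\fc''$ has full measure, dominated convergence gives
$$
\Theta(0)=i^{r_-}\int_\fc\cW\big[e^{-\frac{i\pi}4(E+r)}\Phi\big](Y)\,e^{-(\tau-i\epsilon)|Y_+|^2-(\tau+i\epsilon)|Y_-|^2}\,dY .
$$
Now let $\epsilon\downarrow0$ and replace $Y$ by $\tau^{-\frac12}Y$. Since $\cW$ commutes with positive dilations, we obtain (\ref{eq rotation}).
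\end{proof}

\subsection{Proof of Theorem \ref{Thm main}(ii)}
Let $\phi$ be as in Lemma \ref{Lemma transfer}. Then $M_\lambda f=(M\phi)_\lambda$, and $\phi$ has Taylor series $\sum_\lambda f_\lambda$. Fix $\lambda\ge-m$. Choose $N$ so that Proposition \ref{Prop rotation} applies to $M\phi$ for all $\fc\in\cC$ and all degrees $\lambda'\le\lambda$. Let $p\in\Delta^N\cI$ be homogeneous. Since $pe^{-i\tau Q}$ is $H$-invariant, (\ref{eq Weyl}) gives
\begin{equation}\label{eq two sides}
\int_\fq\phi\,p\,e^{-i\tau Q}\,dY=\kappa\sum_{\fc\in\cC}\frac1{|W_H(\fc)|}\int_\fc(M\phi)\,pJ\,e^{-i\tau Q}\,dY .
\end{equation}
Put $s(\lambda')=\frac12(\lambda'+n+\deg p)$. We expand both sides for $\tau\to\infty$, up to an error $o(\tau^{-s(\lambda)})$, in the functions
$$
(i\tau)^{-s(\lambda')}\big(\log(i\tau)\big)^j\qquad(\lambda'\le\lambda,\ j\ge0).
$$
No non-trivial finite linear combination of these functions is $o(\tau^{-s(\lambda)})$. We may therefore compare the coefficients with $\lambda'=\lambda$ and $j=0$.

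On the left-hand side we use the method of stationary phase \cite[Lemma 7.7.3]{Ho}. With $n_-=\dim(\fq\cap\fk)$ it gives the expansion
$$
i^{n_-}\pi^{\frac n2}(i\tau)^{-\frac n2}\sum_{j\geq0}\frac{\Box_\fq^j(\phi p)(0)}{j!\,(4i\tau)^j}.
$$
For a polynomial $g$ on $\fq_\C$ we have $\int_{\fq^d}ge^{-Q}\,dZ=\pi^{\frac n2}\sum_j\Box_\fq^jg(0)/(j!\,4^j)$. Let $\fa^+$ be an open Weyl chamber in a maximal abelian subspace $\fa$ of $\fq^d$. Then the coefficient in question is
\begin{equation}\label{eq left}
i^{n_-}\int_{\fq^d}f_\lambda\,p\,e^{-Q}\,dZ
=i^{n_-}\kappa\int_{\fa^+}\Big(\int_Uf_\lambda(uZ)\,du\Big)p(Z)J(Z)e^{-Q(Z)}\,dZ .
\end{equation}

On the right-hand side of (\ref{eq two sides}) we choose $\chi$ equal to $1$ on the support of $M\phi$ and write
$$
M\phi=\sum_{\lambda'\le\lambda}\chi M_{\lambda'}f+\chi R_\lambda(M\phi).
$$
By Lemma \ref{Lemma cutoff}(i) the remainder contributes $O(\tau^{-s(\lambda)-\frac18})$. By Lemma \ref{Lemma cutoff}(ii) and Proposition \ref{Prop rotation}, the term with index $\lambda'$ contributes, up to a rapidly decreasing error, $(i\tau)^{-s(\lambda')}$ times a polynomial in $\log(i\tau)$. The constant term of this polynomial is
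$$
i^{r_-}\int_\fc\cW(pJM_{\lambda'}f)(Y)\,e^{-|Y|^2}\,dY .
$$
By Lemma \ref{Lemma phase} and the identity $r_-=n_--\nu(\fc)$, the coefficient on the right-hand side is therefore
$$
i^{n_-}\kappa\sum_{\fc\in\cC}\int_\fc\omega(Y)\,\cW(M_\lambda f)(Y)\,p(Y^d)J(Y^d)e^{-Q(Y^d)}\,dY .
$$
The map $Y\mapsto Y^d$ is an isometry, and every Weyl chamber in every $\fc^d$ is $U$-conjugate to $\fa^+$. Hence the last expression equals
\begin{equation}\label{eq right}
i^{n_-}\kappa\int_{\fa^+}\Big(\sum_{Y\in\cY(Z)}\omega(Y)\cW(M_\lambda f)(Y)\Big)p(Z)J(Z)e^{-Q(Z)}\,dZ .
\end{equation}

Let $\Psi$ be $\Delta^NJ$ times the difference of the two sides of (\ref{eq main}), viewed as a function of the regular element $Z\in\fa$. It is continuous and Weyl group invariant, and by Proposition \ref{Prop rotation} it is bounded by a polynomial. The equality of (\ref{eq left}) and (\ref{eq right}) says that
$$
\int_\fa\Psi\,q\,e^{-Q}\,dZ=0
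$$
for all invariant polynomials $q$. By averaging over the Weyl group this holds for all polynomials $q$. The Fourier transform of $\Psi e^{-Q}$ is thus an entire function with zero Taylor series, and $\Psi=0$. Every regular element of $\fq^d$ is $U$-conjugate to an element of $\fa$, so (\ref{eq main}) is proved.\qed

\subsection{Proof of Theorem \ref{Thm main}(iii)}\label{Subsection proof iii}
Let $\fc\in\cC$ and $Y\in\fc''$. Let $q:[0,\frac\pi2]\to\cV_m$ be the solution of the linear equation
$$
q'(\psi)=-\Gamma\big(Y(\psi),Y'(\psi)\big)\,q(\psi),\qquad q(\tfrac\pi2)=1 .
$$
Let $\Pi_Y$ be the spectral projection of $\cV_m$ onto the generalized kernel of $E_Y$. The $\cI$-module $\cP$ is generated by polynomials whose degree is at most the number of reflections in $W$, and this number is at most $m$. Hence $\Pi_Yq(0)$ is represented by a polynomial $p_Y$ of degree at most $2m$. We define $\cD_Y$ to be the operator $D_{p_Y}$ with its coefficients frozen at $Y$.

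Let $u\in\cS_m$. By (\ref{eq system}) the function $\psi\mapsto\bu(Y(\psi))(q(\psi))$ is constant, so that
$$
\bu(Y)(q(0))=\cW u(Y).
$$
Assume that $u$ is quasi-homogeneous of degree $\lambda$. By Lemma \ref{Lemma system}(ii) the functional $\bu(Y)\circ\Pi_Y$ equals $\bu(Y)$ if $\lambda=0$, and it vanishes otherwise. Therefore
\begin{equation}\label{eq D_Y}
\cD_Yu(Y)=\begin{cases}\cW u(Y)&(\lambda=0),\\0&(\lambda\ne0).\end{cases}
\end{equation}
For $\lambda\le0$ and $t>0$ the function $M_\lambda f(t\dotvar)$ lies in $\cS_m$ by Proposition \ref{Prop expansion}(iii). From (\ref{eq D_Y}) and (\ref{eq differentiated remainder}) we obtain
$$
\cD_Y\big[Mf(t\dotvar)\big](Y)=\cW(M_0f)(tY)+O(t^{\frac14}).
$$
We multiply by $\omega(Y)=\omega(tY)$ and sum over $\cY(Z)$. Since $t\cY(Z)=\cY(tZ)$, part (ii) of the theorem shows that the sum equals $f(eH)+O(t^{\frac14})$. This proves (\ref{eq limit}).\qed

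%%% ----------------------------------------------------------------------
\section{Even multiplicities}
\label{Section Even}
%%% ----------------------------------------------------------------------
In this section all $m_\alpha$ are even. Then $\Sigma$ is reduced, since $m_{2\alpha}$ is odd whenever $\alpha$ and $2\alpha$ are roots. Besides groups and the spaces $G_\C/G_\R$, the condition holds for all real forms of the pairs $(\mathfrak{sl}_{2l},\mathfrak{sp}_{2l})$ and $(\mathfrak e_6,\mathfrak f_4)$.

\subsection{The formula}
We use Opdam's shift operators \cite{Op89}, in the form given by Heckman \cite{Hec}. For $j\ge0$ let $T^{(j)}$ denote the Dunkl operators with parameters $\min(j,k_\alpha)$. For $1\le j\le k:=\max_\alpha k_\alpha$ put
$$
\pi_j=\prod_{\alpha\in\Sigma^+,\ k_\alpha\ge j}\alpha .
$$
Let $\cG_j$ be the differential operator with coefficients in $\cP[\Delta^{-1}]$ that acts on $\cI$ by
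$$
\cG_jg=\pi_j(T^{(j-1)})(\pi_jg).
$$
It preserves $\cI$, is $W$-invariant and is homogeneous of degree $0$. The constant $\cG_j1$ is positive, because Dunkl's pairing is positive definite for non-negative parameters \cite{Du91}. We define
$$
\cG=\frac{\cG_1\cdots\cG_k}{(\cG_11)\cdots(\cG_k1)},
$$
so that $\cG1=1$. If all $m_\alpha$ equal $2$, then $\cG$ is a multiple of Harish-Chandra's operator $\partial(\pi_1)\circ\pi_1$.

Let $\mu(\fc)$ be the sum of the multiplicities of the positive roots that vanish on $\fc_+$.

\begin{Thm}\label{Thm even}
Assume that all $m_\alpha$ are even and let $f\in C_c^\infty(G/H)$. For $\fc\in\cC$ and $Y\in\fc'$ the limit
$$
\lim_{t\downarrow0}(\cG Mf)(tY)
$$
exists, and it depends only on the connected component of $\fc'$ that contains $Y$. Let $\Lambda_\fc f$ be the mean of these limits over the components. Then
$$
f(eH)=\sum_{\fc\in\cC}i^{\,\mu(\fc)-\nu(\fc)}\,[W:W_H(\fc)]\,\Lambda_\fc f .
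$$
\end{Thm}

\subsection{Proof of Theorem \ref{Thm even}}
We first recall the shift relation from \cite{Hec}. The polynomial $Q(T^{(j-1)})\pi_j$ transforms under $W$ in the same way as $\pi_j$. It is therefore divisible by $\pi_j$, and so it vanishes for reasons of degree. For $g\in\cI$ the Leibniz rule then gives
$$
Q(T^{(j-1)})(\pi_jg)=\pi_j\,Q(T^{(j-1)})g+2B(\grad\pi_j,\grad g)=\pi_j\,Q(T^{(j)})g.
$$
By (\ref{eq Heckman}) it follows that $q(T^{(j-1)})(\pi_jg)=\pi_j\,q(T^{(j)})g$ for every $q\in\cI$. As the Dunkl operators commute and $T_v^{(0)}=\partial_v$, we obtain
$$
\partial(q)\circ\cG=\cG\circ D_q\qquad(q\in\cI).
$$

Let $\lambda\leq 0$. By Proposition \ref{Prop expansion}(iii), the function $\cG M_\lambda f$ is annihilated by $\partial(q)$ for all homogeneous $q\in\cI$ of degree larger than $m$. The ideal generated by these $q$ contains all homogeneous polynomials of high degree. Hence $\cG M_\lambda f$ is a polynomial on each component of $\fc'$. It is also quasi-homogeneous of degree $\lambda$, so it vanishes for $\lambda<0$ and is locally constant for $\lambda=0$. By (\ref{eq differentiated remainder}) the limit in the theorem exists and equals $\cG M_0f(Y)$.

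The definition of $\cG$ is compatible with conjugation by $U$, and $\cG$ commutes with analytic continuation. We apply $\cG$ to (\ref{eq main}) with $\lambda=0$, as an identity of functions of $Z\in\fa^+$. Since $\cG1=1$ and $\cG M_0f$ is locally constant, we find
$$
f(eH)=\sum_{Y\in\cY(Z)}\omega(Y)\,\cG M_0f(Y).
$$
The roots with $\theta\alpha\ne\pm\alpha$ contribute to $\mu(Y)$ in pairs, so that $\mu(Y)\equiv\mu(\fc)$ modulo $4$. Each of these roots vanishes on a subspace of $\fc$ of codimension $2$. The reflections in the remaining roots thus generate a subgroup of $W$ that permutes the components of $\fc'$ transitively. This subgroup preserves $\fc_+$ and $\fc_-$, hence also $\cY(Z)\cap\fc$. The $|W|$ points of $\cY(Z)\cap\fc$ are therefore equally distributed over the components, and the formula follows.\qed

%%% ----------------------------------------------------------------------
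\section{Necessity of both Cartan subspaces for $\SO(3,2)_e/\SO(2,2)_e$}
\label{Section Example}
%%% ----------------------------------------------------------------------
Let $G/H=\SO(3,2)_e/\SO(2,2)_e$. We identify $\fq$ with $\R^2\times\R^2$ so that $Q(x,y)=|x|^2-|y|^2$. The set $\cC$ consists of a line $\fc_1\subset\fp$ and a line $\fc_2\subset\fk$, and the regular orbits are the quadrics $Q=\pm t^2$ with $t>0$.

\begin{Prop}
For $j=1,2$ there is an $f\in C_c^\infty(G/H)$ with $f(eH)=1$ such that $Mf$ vanishes on $\fc_j'$ near the origin.
\end{Prop}

\begin{proof}
Let $\phi(x,y)=g(|x|^2,|y|^2)$ be smooth and compactly supported, and let $Y_j\in\fc_j$ be unit vectors. Here $\kappa J(tY_j)=2\pi^2t^3$, and polar coordinates in $x$ and $y$ give
$$
M\phi(tY_1)=t^{-2}\int_0^\infty g(s+t^2,s)\,ds,\qquad
M\phi(tY_2)=t^{-2}\int_0^\infty g(s,s+t^2)\,ds .
$$
Take $g(s',s)=\eta(s'-s)\eta(s)$, where $\eta\in C_c^\infty(\R)$ has small support, $\eta(0)=1$ and $\int_0^\infty\eta(s)\,ds=0$. Then $\phi$ has small support, $\phi(0)=1$ and $M\phi=0$ on $\fc_1'$. The proof of Lemma \ref{Lemma transfer} shows that $\Exp$ is injective on the invariant neighborhood $\Omega$ of $0$. We may therefore take for $f$ the function obtained by transporting $\phi$ with $\Exp$. For $j=2$ we interchange $x$ and $y$.
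\end{proof}

\begin{Rem}
For the first function in the proof we have
$$
M\phi(tY_2)=-t^{-2}\eta(-t^2)\int_0^{t^2}\eta(s)\,ds,
$$
so that $M_0f=-1$ on $\fc_2'$. On this line $\mu=3$, $\nu=1$ and $|W_H(\fc_2)|=2$. Each of the two points of $\cY(Z)\cap\fc_2$ thus has weight $-\frac12$, and the sum in Theorem \ref{Thm main}(ii) equals $1=f(eH)$.
\end{Rem}

\begin{thebibliography}{99}
\bibitem{Du89} C.~F. Dunkl, Differential-difference operators associated to reflection groups, \emph{Trans. Amer. Math. Soc.} 311 (1989), 167--183.
\bibitem{Du91} C.~F. Dunkl, Integral kernels with reflection group invariance, \emph{Canad. J. Math.} 43 (1991), 1213--1227.
\bibitem{FJ} M. Flensted-Jensen, Discrete series for semisimple symmetric spaces, \emph{Ann. of Math.} 111 (1980), 253--311.
\bibitem{GG} I.~M. Gelfand and M.~I. Graev, Analogue of the Plancherel formula for the classical groups, \emph{Trudy Moskov. Mat. Obshch.} 4 (1955), 375--404.
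\bibitem{GGOR} V. Ginzburg, N. Guay, E. Opdam and R. Rouquier, On the category $\mathcal O$ for rational Cherednik algebras, \emph{Invent. Math.} 154 (2003), 617--651.
\bibitem{Gr} T. Grouy, Orbital integrals on Lorentzian symmetric spaces, arXiv:1804.08504.
\bibitem{Ha} P. Harinck, Fonctions orbitales sur $G_\C/G_\R$. Formule d'inversion des int\'egrales orbitales et formule de Plancherel, \emph{J. Funct. Anal.} 153 (1998), 52--107.
\bibitem{HJ} P. Harinck and N. Jacquet, Distributions propres invariantes sur la paire sym\'etrique $(\mathfrak{gl}(4,\R),\mathfrak{gl}(2,\R)\times\mathfrak{gl}(2,\R))$, arXiv:1102.0963.
\bibitem{HC57} Harish-Chandra, A formula for semisimple Lie groups, \emph{Amer. J. Math.} 79 (1957), 733--760.
\bibitem{HC64} Harish-Chandra, Some results on an invariant integral on a semisimple Lie algebra, \emph{Ann. of Math.} 80 (1964), 551--593.
\bibitem{Hec} G.~J. Heckman, A remark on the Dunkl differential-difference operators, in: \emph{Harmonic analysis on reductive groups}, Progr. Math. 101, Birkh\"auser, 1991, 181--191.
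\bibitem{He59} S. Helgason, Differential operators on homogeneous spaces, \emph{Acta Math.} 102 (1959), 239--299.
\bibitem{He84} S. Helgason, \emph{Groups and geometric analysis}, Academic Press, 1984.
\bibitem{Ho} L. H\"ormander, \emph{The analysis of linear partial differential operators I}, Springer, 1983.
\bibitem{KR} B. Kostant and S. Rallis, Orbits and representations associated with symmetric spaces, \emph{Amer. J. Math.} 93 (1971), 753--809.
\bibitem{Op89} E.~M. Opdam, Some applications of hypergeometric shift operators, \emph{Invent. Math.} 98 (1989), 1--18.
\bibitem{Op93} E.~M. Opdam, Dunkl operators, Bessel functions and the discriminant of a finite Coxeter group, \emph{Compositio Math.} 85 (1993), 333--373.
\bibitem{Or} J. Orloff, Orbital integrals on symmetric spaces, in: \emph{Non-commutative harmonic analysis and Lie groups}, Lecture Notes in Math. 1243, Springer, 1987, 198--239.
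\bibitem{OM} T. Oshima and T. Matsuki, Orbits on affine symmetric spaces under the action of the isotropy subgroups, \emph{J. Math. Soc. Japan} 32 (1980), 399--414.
\end{thebibliography}

\end{document}
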